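\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prob}{Problem}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\HH{\mathbb H}
\def\e{\mathrm e}
\def\Om{\Omega}
\def\pa{\partial}
\def\vp{\varphi}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cO{\mathcal O}
\def\cU{\mathcal U}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{\Large\bf Observability for advection-diffusion equations with measurable coefficients and a generic potential, and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Carleman estimates require regular leading coefficients, and for H\"older continuous ones their main consequences can be false. We prove that observability and unique continuation are restored, for arbitrary bounded measurable coefficients, by almost every small smooth perturbation of the potential. With a time-dependent perturbation we obtain observability and null controllability in every dimension, at the optimal cost up to a logarithmic factor in the exponent, and uniqueness in the lateral Cauchy problem for $n\ge2$. With a time-independent perturbation we obtain a spectral inequality for $n\ge3$. As an application, we prove stability for inverse source and initial value problems for time-fractional diffusion equations of arbitrary orders in such media.

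\medskip
\noindent{\bf Keywords } advection-diffusion equation, measurable coefficients, observability, lateral Cauchy problem, spectral inequality, time-fractional inverse source problem
\end{abstract}

\section{Introduction and main results}

Solute transport in aquifers is modeled by the advection-diffusion equation or, when the concentration has long tails, by the same equation with additional time-fractional derivatives \cite{SB}. The basic theoretical question is whether measurements in a small region determine the state and the sources in a stable way. Li, Huang and Yamamoto \cite{LHY} studied it for fractional orders below $\frac12$ and rational orders up to $\frac34$, by perturbing the parabolic Carleman estimate. Lin and Nakamura \cite{LN} proved unique continuation for general orders. These works need differentiable diffusion coefficients, although the media that motivate the models are highly heterogeneous. The restriction is already present for the classical equation, and it is the subject of this paper.

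Let $\Om\subset\R^n$ be a bounded connected Lipschitz domain and $T>0$. We consider
\begin{equation}\label{equ}
L_Vu:=\pa_tu-\Div(A\nabla u+\mathbf b_1u)+\mathbf b_2\cdot\nabla u+(c+V)u=0.
\end{equation}
The coefficients $A,\mathbf b_1,\mathbf b_2,c$ are fixed real, bounded, measurable functions on $\R^n\times\R$, and the matrix $A$ is symmetric and uniformly positive definite. Nothing else is assumed about them. Solutions are real weak solutions, and $\|\cdot\|$ is the norm of $L^2(\Om)$.

With $V=0$ no general positive result is possible. Following Pli\'s \cite{P} and Miller \cite{M74}, Filonov \cite{F} constructed for $n\ge3$ a matrix $A(x)$, H\"older continuous of every order below one, for which $-\Div A\nabla$ has a compactly supported eigenfunction. We show that such behavior is exceptional.

Fix any $\varepsilon>0$ and a smooth function $\vartheta\not\equiv0$ with $0\le\vartheta\le1$, supported in the open unit ball of $\R^{n+1}$ or $\R^n$, respectively. Set
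\begin{align}
V(x,t)&=\varepsilon\sum_{j\ge1}j^{-j}\sum_{(\nu,\mu)\in\Z^n\times\Z}\xi_{j\nu\mu}\,\vartheta(2^jx-\nu,\,4^jt-\mu),\label{Vt}\\
\text{or}\qquad V(x)&=\varepsilon\sum_{j\ge1}j^{-j}\sum_{\nu\in\Z^n}\xi_{j\nu}\,\vartheta(2^jx-\nu),\label{Vx}
\end{align}
where the $\xi$'s are independent and uniformly distributed on $[-1,1]$. Every realization is smooth, and $\|V\|_{C^r}\le C_r\varepsilon$ for every $r$. The law of $V$ does not depend on the equation. Since $c$ is arbitrary, our results hold for almost every potential in the sense of prevalence \cite{HSY}, and in particular for a dense set of potentials.

\begin{thm}\label{thm-obs}
Let $n\ge1$ and let $V$ be given by \eqref{Vt}. Almost surely, for every measurable $\omega\subset\Om$ of positive measure there is $C>0$ such that
\[
\|u(t_2)\|\le\exp\Big(\frac{C}{t_2-t_1}\log^{15}\Big(\e+\frac1{t_2-t_1}\Big)\Big)\,\|u\|_{L^2(\omega\times(t_1,t_2))}
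\]
for all $0\le t_1<t_2\le T$ and all solutions of \eqref{equ} in $\Om\times(t_1,t_2)$ with $u=0$ on $\pa\Om$ and $u(t_1)\in L^2(\Om)$.
\end{thm}

After time reversal the adjoint equation has the same form. Hence, by duality, \eqref{equ} is almost surely null controllable from every such $\omega$ in every time. Even for the heat equation the factor cannot in general be better than $\e^{C/(t_2-t_1)}$.

The next result needs no initial or boundary condition.

\begin{thm}\label{thm-ucp}
Let $n\ge2$ and let $V$ be given by \eqref{Vt}. Almost surely the following holds for every connected open set $\Om'\subset\R^n$, every nonempty open $\omega\subset\Om'$ and every open interval $I$. If $u$ solves \eqref{equ} in $\Om'\times I$ and vanishes in $\omega\times I$, then $u=0$ in $\Om'\times I$.
\end{thm}

A solution with zero Cauchy data on an open part of $\pa\Om$ can be extended by zero across that part. So Theorem \ref{thm-ucp} gives uniqueness in the lateral Cauchy problem.

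For a medium that does not change in time, the perturbation should not change in time either. Let $A$ and $c$ be independent of $t$, and let
\[
\cA_V=-\Div(A\nabla\,\cdot)+c+V
\]
be the Dirichlet operator in $L^2(\Om)$. We denote by $E_\Lambda(V)$ the span of its eigenfunctions with eigenvalues at most $\Lambda$.

\begin{thm}\label{thm-spec}
Let $n\ge3$ and let $V$ be given by \eqref{Vx}. Almost surely, for every nonempty open $\omega\subset\Om$ there is $C>0$ such that
\begin{equation}\label{spec}
\|v\|\le\exp\big(C\Lambda^{\frac n{2n-2}}\log^{10}\Lambda\big)\,\|v\|_{L^2(\omega)}\qquad\text{for all }\Lambda\ge2,\ v\in E_\Lambda(V).
\end{equation}
\end{thm}

The exponent is at most $\frac34$. A spectral inequality with any exponent below one implies null controllability in every time \cite{LR,M10}. Thus $\pa_t+\cA_V$ is almost surely null controllable from every open set.

We now return to the fractional model. Let $0<\alpha_\ell<\dots<\alpha_1<1$ be arbitrary, let $q_j\ge0$ be constants, and let $\pa_t^{\alpha}$ be the Caputo derivative. For $R\in C^1[0,T]$ with $R(0)\ne0$ we consider
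\begin{equation}\label{frac}
\pa_tu+\sum_{j=1}^\ell q_j\pa_t^{\alpha_j}u+\cA_Vu=R(t)f(x),\qquad u(0)=u_0.
\end{equation}

\begin{prob}
From $u|_{\omega\times(0,T)}$, determine $g=f$ when $u_0=0$, or $g=u_0$ when $f=0$.
\end{prob}

\begin{thm}\label{thm-isp}
Let $V$ be a realization for which \eqref{spec} holds and $\cA_V\ge0$. There is $C>0$ such that, in both cases, every $g\in H_0^1(\Om)$ with $\|g\|_{H^1(\Om)}\le M$ satisfies
\[
\|g\|\le CM\Big(\log\Big(\e+\frac M\cD\Big)\Big)^{-1/2},\qquad \cD:=\|u\|_{L^2(\omega\times(0,T))}.
\]
\end{thm}

In these theorems the constants may depend on $\omega$ and on the realization of $V$. By Filonov's example, all four conclusions can fail for $V=0$.

Observability and spectral inequalities go back to \cite{FI,LR,JL}. They are known for Lipschitz leading coefficients \cite{IY,BM}, recently with rather singular potentials \cite{LT}, and for jumps across smooth interfaces \cite{LRR}. Measurable time-independent coefficients were treated for $n=1$ in \cite{AE}. We know of no published result of this kind for general measurable coefficients when $n\ge3$.

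We use no Carleman estimate. Near a point where $u$ is not small, a bump of $V$ acts as a random source, so it is unlikely that $u$ is much smaller at a neighboring point. A family of solutions with $d$ parameters can defeat only about $d$ such constraints. This limits the rate at which any member of the family can decay. The counting is a quantitative form of transversality, as in \cite{U}, and uses a net argument of the type familiar for random rectangular matrices \cite{RV}. The closest ideas we know are the probabilistic unique continuation principles of Ding and Smart \cite{DS} and Li, Liu and Zhang \cite{LLZ} for lattice Schr\"odinger operators. They also set random sources against the dimension of the data, but they rely on solving the lattice equation layer by layer.

Section \ref{sec-prop} proves the propagation estimate in an abstract form. Section \ref{sec-time} applies it to Theorems \ref{thm-obs} and \ref{thm-ucp}, and Section \ref{sec-static} to Theorems \ref{thm-spec} and \ref{thm-isp}. Section \ref{sec-rem} lists what remains open.

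\section{A propagation estimate for random potentials}\label{sec-prop}

\subsection{Setting}

We treat two cases together. In the \emph{stationary case} $V$ is given by \eqref{Vx}, $z=x$, and $D=n\ge3$. In the \emph{parabolic case} $V$ is given by \eqref{Vt}, $z=(x,t)$, $|z|=\max(|x|,|t|^{1/2})$, and $D=n+2$. A ball $B(z,r)$ has measure proportional to $r^D$. The functions $\vartheta(2^jx-\nu,\dots)$ are called the \emph{bumps of generation $j$}.

We use the De Giorgi--Nash--Moser local boundedness and H\"older estimates \cite{AS}. We also use Aronson's bounds \cite{A}. On bounded time intervals, the Dirichlet Green function $\Gamma$ of $L_V$ satisfies
\begin{gather}
0\le\Gamma(x,t;y,s)\le C(t-s)^{-n/2}\e^{-|x-y|^2/C(t-s)},\label{up}\\
\Gamma(x,t;y,s)\ge C^{-1}h^{-n}\quad\text{if } |x-y|\le6h,\quad \tfrac12h^2\le t-s\le6h^2,\quad B(y,18h)\subset\Om,\label{low}
\end{gather}
for $h\le1$. The same bounds hold for the fundamental solution. All these constants are uniform in the realization of $V$.

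Let $k$ be a large integer and $b\ge2$ a fixed number. Suppose we are given an open set $\cO$, contained in a fixed bounded set, a number $h\in[k^{-b},1]$, and an integer $d\in[\sqrt k,k^b]$. A pair $(z,z')$ is an \emph{$h$-step} if
\[
B(z,20h)\subset\cO,\qquad h\le|x'-x|\le5h,\qquad\text{and, in the parabolic case, } h^2\le t'-t\le5h^2.
\]
Suppose also that for each realization $V$ we are given a set $\cU(V)$ of continuous functions from $\cO$ to a real separable Hilbert space $\HH$, bounded by $\e^k$. We assume the following, with $C_0$ and $\theta>0$ independent of $k$.

\begin{itemize}
\item[(H1)] If $u\in\cU(V)$, $r\le r'\le1/k$ and $B(y,r')\subset\cO$, then
\[
\sup_{B(y,r)}|u-u(y)|\le C_0(r/r')^\theta\sup_{B(y,r')}|u|.
\]
\item[(H2)] For each realization $V^0$ with $\cU(V^0)\neq\emptyset$, there are a linear space $E$ of continuous $\HH$-valued functions with $\dim E\le d$, and an operator-valued kernel $G=G_1+G_2$, such that:
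\begin{itemize}
\item[(a)] $|G_1(z,y)|\le C_0|z-y|^{2-D}$, $|G_2|\le k^b$, and $G_2(z,y)=\sum_{l\le d}\phi_l(z)\Psi_l(y)$ with scalar $\phi_l$.
\item[(b)] $\langle G_1(y',y)s,s\rangle\ge C_0^{-1}h^{2-D}|s|^2$ for $s\in\HH$, whenever $(z,z')$ is an $h$-step, $y\in B(z,h/4)$ and $y'\in B(z',h/4)$.
\item[(c)] If $V-V^0$ has compact support in $\cO$ and $u\in\cU(V)$, then some $u^0\in E$ satisfies
\[
\big|u-u^0+G[(V-V^0)u]\big|\le\e^{-7k}\quad\text{in }\cO,\qquad\text{where } G[w](z):=\int G(z,y)w(y)\,dy.
\]
\end{itemize}
\end{itemize}

In our applications $\cU(V)$ is defined by Borel conditions. The events below are then projections of Borel subsets of Polish spaces, so they are measurable for the completed measures.

With a constant $C_1$ to be chosen, we set
\[
H=2C_1\log k\,\log\log k,\qquad \delta=\e^{-H/2},\qquad \kappa(z,y)=\Big(1+\frac{|z-y|}h\Big)^{4-2D}.
\]
A \emph{level} is a number $p\in\{0,H,2H,\dots\}$ with $p+H\le5k$. A point $z$ is a \emph{drop} of $u$ at level $p$ if, for some $h$-step $(z,z')$,
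\begin{equation}\label{drop}
|u(z)|\ge\e^{-p},\qquad \big|\{y'\in B(z',h/4):|u(y')|\le\delta^2\e^{-p}\}\big|\ge k^{-3}h^D.
\end{equation}

\subsection{Counting the drops}

\begin{lem}\label{lem-key}
Assume \textup{(H1)} and \textup{(H2)}. There are constants $C_1,C_2,\epsilon_0>0$ such that, for large $k$, the following holds outside an event of probability $\e^{-\sqrt k}$. For every $u\in\cU(V)$ and every level $p$ there are fewer than $C_2d$ points $z_l$ such that
\[
\sum_l\kappa(z,z_l)>\epsilon_0\qquad\text{for every drop $z$ of $u$ at level $p$.}
\]
\end{lem}

\begin{proof}
Let $N=C_2d$ with an integer $C_2\ge8$. We write $P$ for any factor bounded by $\exp(C\log k\log\log k)$, where $C$ does not depend on $C_1$. We choose $C_1$ last, so that $P\delta\le1$ wherever this product occurs.

If the conclusion fails for some $u$ and $p$, we can successively choose drops $z_1,\dots,z_N$ with
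\begin{equation}\label{sep}
\sum_{l<i}\kappa(z_i,z_l)\le\epsilon_0,\qquad i=1,\dots,N.
\end{equation}
For small $\epsilon_0$ this gives $|z_i-z_l|\ge20h$ when $i\ne l$. Let $(z_i,z_i')$ be the steps in \eqref{drop}.

\medskip
\emph{Step 1: reduction to a fixed configuration.}
Let $r=k^{-b-2}$, and let $y_i$ maximize $|u(y)|\e^{-|y-z_i|/r}$ on $\overline{B(z_i,h/4)}$. Since $|u|\le\e^k$ and $p\le5k$, we have
\[
|y_i-z_i|\le6kr\le6h/k,\qquad |u(y_i)|\ge\e^{-p},\qquad |u|\le\e\,|u(y_i)|\ \text{ on }B(y_i,r).
\]
Fix $j$ with $2^{-j}\le r/k<2^{1-j}$, and put $\varepsilon_j=\varepsilon j^{-j}$. Then $1/\varepsilon_j\le P$. Choose a bump $W_i$ of generation $j$ supported in $B(y_i,C2^{-j})$. Choose $a_i\in\e^{-p}\{1,2,4,\dots\}$ with $a_i\le|u(y_i)|<2a_i$. Let $y_i'$ be any point of the set in \eqref{drop}. By (H1), the vectors $s_i=u(y_i)/a_i$ satisfy
\begin{equation}\label{event}
1\le|s_i|\le2,\qquad |u/a_i-s_i|\le k^{-\theta/2}\ \text{ on }\supp W_i,\qquad |u(y_i')|\le\delta^2\e^{-p}.
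\end{equation}

Call $(p,(W_i),(a_i),(y_i'))$ a \emph{configuration} if there are $h$-steps $(z_i,z_i')$ satisfying \eqref{sep} with $\supp W_i\subset B(z_i,h/4)$ and $y_i'\in B(z_i',h/4)$. For a fixed configuration, let $\cE$ be the event that \eqref{event} holds for all $i$, for some $u\in\cU(V)$ and some vectors $s_i$. We will prove
\begin{equation}\label{claim}
\mathbb P(\cE)\le P^N\delta^{N/4}.
\end{equation}

This suffices. There are at most $P^N$ choices of $(p,(W_i),(a_i))$. If the lemma fails for $V$, then for one of these choices $\cE$ occurs for a set of $(y_i')\in\cO^N$ of measure at least $(k^{-3}h^D)^N$. By Fubini's theorem and Markov's inequality, the probability of failure is at most $P^N\delta^{N/4}$. For large $C_1$ this is at most $\e^{-N}\le\e^{-\sqrt k}$.

\medskip
\emph{Step 2: linearization.}
Freeze all the random variables except the coefficients $\xi=(\xi_1,\dots,\xi_N)$ of $W_1,\dots,W_N$. Put $\delta_i=\delta\e^{-p}/a_i$. Partition $[-1,1]^N$ into rectangular cells whose $i$-th side has length in $[\delta_i/2,\delta_i]$. It is enough to bound the proportion of $\cE$ in a cell that meets $\cE$.

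Fix a point $\xi^0$ of $\cE$ in such a cell, and apply (H2) to the corresponding potential $V^0$. In the coordinates $\zeta_i=(\xi_i-\xi_i^0)/\delta_i$, the cell lies in $[-1,1]^N$ and has volume at least $2^{-N}$. For each $\zeta$ in the cell that belongs to $\cE$, choose $u$ as in \eqref{event} and $u^0\in E$ as in (c). Since $\e^{-7k}\le\delta^2\e^{-p}$,
\begin{equation}\label{rep}
u=u^0-\varepsilon_j\delta\e^{-p}\,G\Big[\sum_l\zeta_lW_l\frac u{a_l}\Big]+O(\delta^2\e^{-p}).
\end{equation}
Define the seminorm
\[
\|v\|_*=\max_i\max\Big\{a_i^{-1}\sup_{\supp W_i}|v|,\ \e^p|v(y_i')|\Big\}.
\]
We have $\|u\|_*\le3$, $a_i\ge\e^{-p}$ and $\int|G(z,y)|\,dy\le P$. So \eqref{rep} gives $\|u-u^0\|_*\le P\delta$ and $\|u^0\|_*\le4$.

The set $\{v\in E:\|v\|_*\le4\}$ is a union of at most $(C\delta^{-2})^d$ sets of $\|\cdot\|_*$-diameter at most $\delta^2$. Divide the points $\zeta$ into classes according to the set containing $u^0$. Fix a class and one of its members $\tilde\zeta$, with function $\tilde u$. For any other member, $\|u-\tilde u\|_*\le P\delta$.

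Evaluate \eqref{rep} at $y_i'$ for both members and subtract. The left-hand sides, and the difference of the two functions $u^0$, are $O(\delta^2\e^{-p})$ there. Dividing by $\varepsilon_j\delta\e^{-p}$, we get
\begin{equation}\label{lin}
\Big|G\Big[\sum_l(\zeta_l-\tilde\zeta_l)W_l\frac{\tilde u}{a_l}\Big](y_i')\Big|\le P\delta,\qquad i=1,\dots,N.
\end{equation}

\medskip
\emph{Step 3: the linear constraints have large rank.}
Let $w=\int W_l$, which does not depend on $l$. Define $X:\R^N\to\R^N\otimes\HH$ by its entries
\[
X_{il}=\frac{h^{D-2}}w\int G_1(y_i',y)W_l(y)\frac{\tilde u(y)}{a_l}\,dy\in\HH.
\]
By (a), (b) and \eqref{event}, for large $k$,
\[
|X_{il}|^2\le C\kappa(z_i,z_l),\qquad |X_{ii}|\ge c_0:=(2C_0)^{-1}.
\]

Let $\Pi$ be the orthogonal projection of $\R^N$ onto the orthogonal complement of the $d$ vectors $(\phi_l(y_i'))_{i\le N}$. It acts on $\R^N\otimes\HH$ and annihilates the contribution of $G_2$ to \eqref{lin}. Hence
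\begin{equation}\label{slab}
|\Pi X(\zeta-\tilde\zeta)|\le P\delta.
\end{equation}
Let $X_{\rm d}$ be the diagonal part of $X$. Then $|X_{\rm d}\zeta|\ge c_0|\zeta|$, and $\Pi X=X_{\rm d}+Y$ with
\[
Y=\Pi(X-X_{\rm d})-(I-\Pi)X_{\rm d}.
\]
By \eqref{sep}, and since $I-\Pi$ has rank at most $d$, the Hilbert--Schmidt norm satisfies
\[
\|Y\|_{HS}^2\le C(\epsilon_0N+d)\le c_0^2N/8,
\]
once $\epsilon_0$ is small and $C_2$ is large. So at most $N/2$ singular values of $Y$ exceed $c_0/2$. By the min-max principle, at least $N/2$ singular values of $\Pi X$ are at least $c_0/2$.

Therefore the set of $\zeta\in[-1,1]^N$ satisfying \eqref{slab} has volume at most $(P\delta)^{N/2}(4\sqrt N)^N$. Summing over the classes, the proportion of $\cE$ in the cell is at most $P^N\delta^{N/2-2d}\le P^N\delta^{N/4}$. This proves \eqref{claim}.
\end{proof}

\subsection{Propagation along chains}

The rest of this section is deterministic. Fix a realization for which the conclusion of Lemma \ref{lem-key} holds, fix $u\in\cU(V)$, and set
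\[
\vp=\min\big\{5k,\ \max\{0,-\log|u|\}\big\}.
\]
A \emph{chain} is a sequence of random points $z_0,\dots,z_m$, with $2\le m\le k^{3/2}$, on an auxiliary probability space with probability $\mathbf P$ and expectation $\mathbf E$. We require that each $(z_l,z_{l+1})$ is an $h$-step. We also require that each $z_l$ is uniformly distributed on a set $Q_l$, which is a Euclidean ball of radius at least $h$, multiplied in the parabolic case by an interval of length at least $h^2$.

The chain \emph{jumps} the level $p$ if $\vp(z_l)\le p$ and $\vp(z_{l+1})\ge p+H$ for some $l$. Clearly,
\begin{equation}\label{alt}
\begin{gathered}
\text{if }\vp(z_0)\le p\text{ and }\vp(z_m)\ge p+H,\text{ then the chain jumps }p\\
\text{or }\vp(z_l)\in(p,p+H)\text{ for some }l.
\end{gathered}
\end{equation}

\begin{lem}\label{lem-jump}
Suppose that $|Q_l|\ge\gamma m^{\beta+1}h^D$ for all $l$, where $\gamma>0$ and $1\le\beta\le2D-4$. Then for every level $p$,
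\[
\mathbf P(\text{the chain jumps }p)\le C_\gamma\big(k^{-1}+d\,m^{-\beta}\log m\big).
\]
The factor $\log m$ can be omitted if $D\ge4$.
\end{lem}

\begin{proof}
Let $Z=\{|u|\le\delta^2\e^{-p}\}$. Call $z'\in Z$ \emph{thin} if $|Z\cap B(z',h/4)|<k^{-3}h^D$. Cover $Q_l$ by $C|Q_l|h^{-D}$ balls of radius $h/8$. A ball containing a thin point meets $Z$ in measure less than $k^{-3}h^D$. So the probability that some $z_l$ is thin is at most $Cmk^{-3}\le C/k$. If the chain jumps $p$ and has no thin point, then it contains a drop.

Fix a point $y$, and let $r_l=1+|z_l-y|/h$ and $r=\min_lr_l$. We have $|r_{l+1}-r_l|\le5$. If $r\le m$, then at least $r$ indices satisfy $r_l\le6r$. Thus in all cases
\[
\max_l\kappa(z_l,y)=r^{4-2D}\le m^{4-2D}+C\sum_{l:\,r_l\le6m}r_l^{3-2D}.
\]
Taking expectations gives
\[
\mathbf E\max_l\kappa(z_l,y)\le m^{-\beta}+C\gamma^{-1}m^{-\beta}\int_1^{6m}s^{2-D}\,ds.
\]
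Sum this over the points $y$ given by Lemma \ref{lem-key} and apply Markov's inequality.
\end{proof}

We now join two distant balls. In the next lemma $m$ is an even integer nearest to $k/\log^4k$. In the stationary case $\cO=\Om$ and $\beta=n-1$. In the parabolic case $\cO=\Om\times I$ and $\beta=n$.

A ball $B(x,\varrho)\subset\R^n$ is \emph{admissible} if $\varrho\in\{1,\frac12,\frac14,\dots\}$ and $B(x,4\varrho)\subset\Om$. A \emph{box} over this ball is the ball itself in the stationary case, and a set $B(x,\varrho)\times(t,t+\varrho^2/m)$ in the parabolic case.

\begin{lem}\label{lem-prop}
Let $k$ be large and $d\le(k/\log^7k)^\beta$. Suppose that the conclusion of Lemma \ref{lem-key} holds for all $h=2^{-i}/m\ge k^{-b}$, $i\ge0$. Let $B_0$ and $B_*$ be admissible balls with radii at least $k^{2-b}$, and let $u\in\cU(V)$ satisfy $|u|\ge\e^{-2k}$ on a box over $B_0$. In the parabolic case, suppose that this box starts at a time $t_0\in I$ at distance at least $k^{-1}\log^6k$ from $\pa I$.

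Then $|u|\ge\e^{-4k}$ on at least one quarter of some box over $B_*$ contained in $\cO$.
\end{lem}

\begin{proof}
Since $\Om$ is a connected Lipschitz domain, $B_0$ and $B_*$ are joined by at most $C\log k$ admissible balls $B(x_i,\varrho_i)$ with
\[
\varrho_i\ge k^{1-b},\qquad \tfrac12\le\varrho_{i+1}/\varrho_i\le2,\qquad |x_{i+1}-x_i|\le\varrho_i.
\]
In the parabolic case let the $i$-th box start at $t_i$, where $t_{i+1}=t_i+2\varrho_i^2/m$. The total time used is $O(k^{-1}\log^5k)$.

Let $\eta$ and $\eta_0$ be independent and uniform in the unit ball and in $(0,1)$. Then
\[
Z_i=(x_i+\varrho_i\eta,\ t_i+\eta_0\varrho_i^2/m)
\]
is uniform in the $i$-th box, where the time coordinate is omitted in the stationary case. With $h=\varrho_i/m$, define $z_l=(1-\frac lm)Z_i+\frac lmZ_{i+1}$ for even $l$. For odd $l$ use the same formula and add $3h$ to the first space coordinate.

Without this addition, each step would move by at most $2h$ in space. With it, the displacement lies in $[h,5h]$. Each step advances time by an amount in $[h^2,5h^2]$. So we have a chain, and $|Q_l|\ge\gamma m^{\beta+1}h^D$ with $\gamma$ depending only on $n$.

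At most $m+1$ intervals $(p,p+H)$ contain a value $\vp(z_l)$. By \eqref{alt} and Lemma \ref{lem-jump},
\[
\mathbf E\vp(Z_{i+1})-\mathbf E\vp(Z_i)\le H(m+3)+Ck\big(k^{-1}+d\,m^{-\beta}\log k\big)\le\frac{Ck}{\log^2k}.
\]
Summing over $i$, the mean of $\vp$ on the last box is at most $2k+Ck/\log k\le3k$. Markov's inequality finishes the proof.
\end{proof}

\section{Time-dependent potentials and their applications}\label{sec-time}

In this section $\HH=\R$ and $G_2=0$. We take for $G_1$ the Green function or the fundamental solution of $L_{V^0}$. Then (H1) is the interior H\"older estimate, and (a), (b) follow from \eqref{up}, \eqref{low}. Only the space $E$ has to be constructed. For this we use a determinant argument in the spirit of the dimension bounds for harmonic functions in \cite{CM,Li}.

\begin{lem}\label{lem-sing}
Let $K=K_k\cdots K_1$, where the $K_i$ are operators between Hilbert spaces with $\|K_i\|_{HS}^2\le S$. If $d\ge\e^{16}S$, then the image of the unit ball under $K$ lies within distance $\e^{-8k}$ of a space of dimension at most $d$.
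\end{lem}

\begin{proof}
The product of the $d$ largest singular values is the norm of the $d$-th exterior power, so it is submultiplicative. For each $K_i$ it is at most $(S/d)^{d/2}$, by the arithmetic-geometric mean inequality. Hence the $d$-th singular value of $K$ is at most $(S/d)^{k/2}\le\e^{-8k}$.
\end{proof}

\subsection{Observability}

\begin{proof}[\bf Proof of Theorem \ref{thm-obs}]
After multiplying solutions by $\e^{-Ct}$, we may assume that $\|u(t)\|$ is nonincreasing for all solutions and all realizations. Let $\tau=\tau_k=k^{-1}\log^{15}k$. For $s\in\tau\Z$ with $[s,s+\tau]\subset[0,T]$, put $\cO=\Om\times(s+\tau/4,s+\tau)$. Let $\cU(V)$ consist of the Dirichlet solutions with $\|u(s)\|\le1$. They are bounded by $C\tau^{-n/4}$ on $\cO$.

By Duhamel's formula, $v=u+G[(V-V^0)u]$ solves $L_{V^0}v=0$ with $v(s)=u(s)$. The evolution from $s$ to $s+\tau/8$ is a product of $k$ evolutions of duration $\tau/(8k)$. By \eqref{up}, each has squared Hilbert--Schmidt norm at most $C(k/\tau)^{n/2}$. Let $E$ consist of the solutions whose value at $s+\tau/8$ lies in the space given by Lemma \ref{lem-sing}. Then $v$ is within $C\tau^{-n/4}\e^{-8k}\le\e^{-7k}$ of $E$, uniformly on $\cO$. So (c) holds with
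\[
d=\lceil C(k/\tau)^{n/2}\rceil\le(k/\log^7k)^n.
\]
There are $O(k\log k)$ choices of $s$ and $h=2^{-i}/m\ge k^{-b}$. By the Borel--Cantelli lemma, almost surely Lemma \ref{lem-prop} applies for all large $k$ and all $s$. The exponent $b$ is fixed below and depends only on $\Om$ and the bounds on the coefficients.

Suppose that $\|u(s)\|=1$ and $\|u(s+\tau)\|\ge\e^{-k}$. Divide $[s+\tau/2,s+3\tau/4]$ into $k$ equal intervals. One of them has a right endpoint $t_0$ with
\[
\|u(t_0-\tau/(4k))\|\le\e\,\|u(t_0)\|.
\]
By \eqref{up}, $|u|\le k^n\|u(t_0)\|$ for $t\ge t_0-\tau/(8k)$. The points within distance $r'=k^{-2n-1}$ of $\pa\Om$ form a set of measure at most $Cr'$. So there is a point $x_0$ outside this set with $|u(x_0,t_0)|\ge C^{-1}\|u(t_0)\|$. By (H1),
\[
|u|\ge(2C)^{-1}\|u(t_0)\|\ge\e^{-2k}
\]
on a box starting at $t_0$ over an admissible ball of radius at least $k^{2-b}$, provided that $b$ is large enough.

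By the Lebesgue density theorem there is an admissible ball $B_*$ with $|\omega\cap B_*|\ge\frac78|B_*|$. By Lemma \ref{lem-prop}, $|u|\ge\e^{-4k}$ on a subset of $\omega\times(s,s+\tau)$ that occupies at least one eighth of a box over $B_*$. For large $k$ this gives $\|u\|_{L^2(\omega\times(s,s+\tau))}\ge\e^{-5k}$.

Every subinterval of $[0,T]$ of length $2\tau_k$ contains one of the intervals $[s,s+\tau_k]$, and the norm is nonincreasing. We have therefore shown that there is $k_*$ such that, for $k\ge k_*$, every solution on $[t-2\tau_k,t]\subset[0,T]$ satisfies
\begin{equation}\label{dich}
\|u(t)\|\le\e^{-k}\|u(t-2\tau_k)\|\qquad\text{or}\qquad\|u(t)\|\le\e^{5k}\|u\|_{L^2(\omega\times(t-2\tau_k,t))}.
\end{equation}

We conclude by a time iteration as in \cite{LR,M10}. Let $k_i=\lceil(8/7)^ik_0\rceil$. We can choose an integer $k_0\ge k_*$ such that
\[
\sum_i2\tau_{k_i}\le t_2-t_1,\qquad k_0\le\frac C{t_2-t_1}\log^{15}\Big(\e+\frac1{t_2-t_1}\Big).
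\]
Apply \eqref{dich} with $k=k_0,k_1,\dots$ on consecutive intervals, going backward from $t_2$. If the first alternative always holds, then $u(t_2)=0$. Otherwise let $j$ be the first index at which it fails. Since $\sum_{i<j}k_i\ge7(k_j-1-k_0)$,
\[
\|u(t_2)\|\le\exp\Big(5k_j-\sum_{i<j}k_i\Big)\|u\|_{L^2(\omega\times(t_1,t_2))}\le\e^{7k_0+7}\|u\|_{L^2(\omega\times(t_1,t_2))}.\qedhere
\]
\end{proof}

\subsection{Application to the lateral Cauchy problem}

Without a boundary condition the dimension $d$ is larger, and we cannot afford the logarithmic losses of Lemma \ref{lem-prop}. We use Lemma \ref{lem-jump} directly and sum over dyadic levels, as in De Giorgi's method.

\begin{proof}[\bf Proof of Theorem \ref{thm-ucp}]
Fix a rational point $x_1$, a rational $r>0$, and bounded intervals $J\Subset\tilde J$ with rational endpoints. Put $\cO=B(x_1,3r)\times J$ and $\cO_0=B(x_1,4r)\times\tilde J$. Let $\cU(V)$ consist of the solutions in $\cO_0$ with $|u|\le1$. We show that almost surely
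\begin{equation}\label{double}
u\in\cU(V),\quad u=0\text{ in }B(x_1,r)\times J\quad\Longrightarrow\quad u=0\text{ in }B(x_1,2r)\times J.
\end{equation}
There are countably many choices of the data, and solutions are locally bounded. So the theorem follows from \eqref{double} and the connectedness of $\Om'$.

Let $G$ be the fundamental solution. Then $v=u+G[(V-V^0)u]$ solves $L_{V^0}v=0$ in $\cO_0$, and $|v|\le C$. Choose cylinders $\cO_0\supset\cO_1\supset\dots\supset\cO_k\Supset\cO$ by moving the radius and both endpoints inward by $c_1/k$ each time, with a small fixed $c_1>0$.

The solutions belonging to $L^2(\cO_{i-1})$ form a Hilbert space. By local boundedness, evaluation at $z$ has squared norm at most $C\dist(z,\pa\cO_{i-1})^{-D}$ on this space, where the distance is parabolic. Hence restriction to $\cO_i$ has squared Hilbert--Schmidt norm at most
\[
C\int_{\cO_i}\dist(z,\pa\cO_{i-1})^{-D}\,dz\le Ck^{D-1}.
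\]
Lemma \ref{lem-sing} and local boundedness give (c) with $d=\lceil Ck^{D-1}\rceil$. We take $b=D$. By the Borel--Cantelli lemma, almost surely the conclusion of Lemma \ref{lem-key} holds for all large $k$ and all $h=r/m$ with integer $m\in[k,k^{3/2}]$.

Suppose that \eqref{double} fails for such a realization. Then $|u|$ has a positive lower bound on a cylinder $Q_0=B(x_0,\varrho)\times J_0$, where $r\le|x_0-x_1|\le2r$, $\varrho<r/2$ and $J_0\Subset J$. Let $z_0$ be uniform in $Q_0$, and set
\[
m=C_3k,\qquad h=\frac rm,\qquad z_l=z_0+\Big(\frac lm(x_1-x_0),\ lh^2\Big).
\]
For large $k$ this is a chain with $\beta=D-1$ and $\gamma=|Q_0|r^{-D}$. Since $D\ge4$, Lemma \ref{lem-jump} bounds the probability of jumping a given level by $C_\gamma(k^{-1}+CC_3^{1-D})$. Fix the integer $C_3$ so that this is at most $\frac12$ for large $k$.

For large $k$ we have $\vp(z_0)\le k$. Also $\vp(z_m)=5k$, because $z_m\in B(x_1,r)\times J$. At least $k/(2H)$ levels satisfy $[p,p+H]\subset[k,2k]$. Put
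\[
\Sigma_k=\{z\in\cO:\e^{-2k}<|u(z)|<\e^{-k}\}.
\]
By \eqref{alt},
\[
\frac k{4H}\le\mathbf E\,\#\{l:z_l\in\Sigma_k\}\le(m+1)\frac{|\Sigma_k|}{|Q_0|}.
\]
Thus $|\Sigma_k|\ge c_2/(\log k\log\log k)$ for all large $k$, with $c_2>0$. The sets $\Sigma_{2^i}$ are disjoint subsets of the bounded set $\cO$, but $\sum_i1/(i\log i)=\infty$. This contradiction proves \eqref{double}.
\end{proof}

\section{Time-independent potentials and their applications}\label{sec-static}

\subsection{The spectral inequality}

A time-independent bump acts at all times at once. We therefore collect the time derivatives of $\e^{-t\cA_V}v$ at $t=0$ into one vector, which solves an elliptic system.

\begin{proof}[\bf Proof of Theorem \ref{thm-spec}]
Adding a constant to $c$, we may assume that $c+V\ge0$ for all realizations. Let $\Lambda$ be a large integer and
\[
k=\lceil\Lambda^{\frac n{2n-2}}\log^9\Lambda\rceil.
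\]
By \eqref{up}, the number of eigenvalues not exceeding $\lambda\ge1$ is at most $C\lambda^{n/2}$. Hence for every $V$ some $\sigma\in[2\Lambda,3\Lambda]\cap\Lambda^{-n}\Z$ satisfies
\begin{equation}\label{gap}
\dist(\sigma,\operatorname{spec}\cA_V)\ge\tfrac12\Lambda^{-n}.
\end{equation}

Fix $\sigma$ in this finite set, and take $\cO=\Om$ and $\HH=\ell^2$. If \eqref{gap} fails, let $\cU(V)=\emptyset$. Otherwise let $\cU(V)$ consist of the functions
\[
u=\big(\sigma^{-j}\cA_V^jv\big)_{j\ge0},\qquad v\in E_\Lambda(V),\quad\|v\|=1.
\]
By \eqref{up}, $|u|\le C\Lambda^{n/4}\le k^n$. If $S$ is the left shift on $\ell^2$, then
\begin{equation}\label{system}
\cA_Vu=\sigma Su.
\end{equation}
Since $\sigma\le k^2$, the H\"older estimate applied to $\langle u,s\rangle$, for all unit vectors $s$, gives (H1).

\medskip
\emph{Step 1: verification of \textup{(H2)}.}
Let $(\lambda_l,\phi_l)$ be the orthonormal eigensystem of $\cA_{V^0}$. Define operators on $\ell^2$ by
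\[
R_l=(\lambda_l-\sigma S)^{-1}\quad\text{if }\lambda_l>\sigma,\qquad R_l=-S^*(\sigma-\lambda_lS^*)^{-1}\quad\text{if }\lambda_l<\sigma.
\]
Since $SS^*=I$, each $R_l$ is a right inverse of $\lambda_l-\sigma S$. By \eqref{gap}, its norm is at most $2\Lambda^n$. For $\lambda_l<\sigma$, the kernel of $\lambda_l-\sigma S$ is spanned by $e_l=((\lambda_l/\sigma)^j)_{j\ge0}$.

By \eqref{system}, $(\cA_{V^0}-\sigma S)u=-(V-V^0)u$. Expanding in the $\phi_l$, we obtain (c), with no error term, for
\[
G(x,y)=\sum_l\phi_l(x)\phi_l(y)R_l,\qquad E=\operatorname{span}\{\phi_le_l:\lambda_l<\sigma\}.
\]

Let $\Gamma_t(x,y)$ be the heat kernel of $\cA_{V^0}$. We write the operator just defined as
\[
G(x,y)=\int_0^{1/(2\sigma)}\Gamma_t(x,y)\,\e^{t\sigma S}\,dt+\sum_l\phi_l(x)\phi_l(y)R_l',\qquad R_l'=R_l-\int_0^{1/(2\sigma)}\e^{-t(\lambda_l-\sigma S)}dt.
\]
For $\lambda_l>\sigma$ we have $R_l'=\e^{-(\lambda_l-\sigma S)/(2\sigma)}R_l$. So $|R_l'|\le C\Lambda^n\e^{-\lambda_l/(2\sigma)}$ for all $l$.

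Let $G_2$ be the part of the last sum with $\lambda_l\le\sigma\log^2k$, and let $G_1=G-G_2$. By \eqref{up},
\[
\sum_l\e^{-\lambda_l/(4\sigma)}|\phi_l(x)\phi_l(y)|\le C\sigma^{n/2}.
\]
Hence $|G_2|\le k^b$ for a suitable $b$, and the rest of the sum is bounded by $C\Lambda^{3n/2}\e^{-(\log^2k)/4}\le1$. The integral term is at most $C|x-y|^{2-n}$ by \eqref{up}. This proves (a), with
\[
d=\lceil C(\Lambda\log^2k)^{n/2}\rceil\le(k/\log^7k)^{n-1}.
\]

For $t\le1/(2\sigma)$ we have $\langle\e^{t\sigma S}s,s\rangle\ge(2-\e^{1/2})|s|^2$. For $h\le1/m$ and large $\Lambda$ we also have $2h^2\le1/(2\sigma)$. Using $\Gamma_t\ge0$, and \eqref{low} for $t\in[h^2,2h^2]$, we obtain (b).

\medskip
\emph{Step 2: propagation.}
The number of pairs $(\sigma,h)$ is polynomial in $k$. By the Borel--Cantelli lemma, almost surely Lemma \ref{lem-prop} applies for all large $\Lambda$ and all $\sigma$.

Let $v\in E_\Lambda(V)$ with $\|v\|=1$, choose $\sigma$ satisfying \eqref{gap}, and form $u$. We have $|v|\le|u|\le k^n$. As in the proof of Theorem \ref{thm-obs}, it follows that $|u|\ge C^{-1}$ on an admissible ball of radius at least $k^{2-b}$, if the fixed exponent $b$ is large enough.

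Let $B_*\Subset\omega$ be an admissible ball. Lemma \ref{lem-prop} gives $\|u\|_{L^2(B_*;\ell^2)}\ge\e^{-5k}$. The $j$-th component of $u$ has norm at most $2^{-j}$. Hence
\begin{equation}\label{somej}
\|\cA_V^jv\|_{L^2(B_*)}\ge\e^{-6k}\qquad\text{for some }j\le8k.
\end{equation}

\medskip
\emph{Step 3: removal of the powers of $\cA_V$.}
The function $F(t)=\cos(t\sqrt{\cA_V})v|_{B_*}$ is entire with values in $L^2(B_*)$, and its norm is at most $\e^{|t|\sqrt\Lambda}$. The wave equation for $\cA_V$ has finite propagation speed, also when the coefficients are only measurable (see \cite{S}). So there is $t_*>0$, independent of $\Lambda$, such that $\|F(t)\|_{L^2(B_*)}\le\|v\|_{L^2(\omega)}$ for real $|t|\le t_*$.

Apply the two-constants theorem in the disc $|t|<2t_*$ slit along $[-t_*,t_*]$. It gives an absolute constant $\mu>0$ such that
\[
\|F(t)\|_{L^2(B_*)}\le\e^{2t_*\sqrt\Lambda}\|v\|_{L^2(\omega)}^\mu\qquad\text{for complex }|t|\le t_*.
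\]
By Cauchy's inequality,
\[
\|\cA_V^jv\|_{L^2(B_*)}\le(2j)!\,t_*^{-2j}\e^{2t_*\sqrt\Lambda}\|v\|_{L^2(\omega)}^\mu.
\]
Together with \eqref{somej}, this yields $\|v\|_{L^2(\omega)}\ge\e^{-Ck\log k}$. This is \eqref{spec} for large integers $\Lambda$. Since $E_\Lambda(V)$ increases with $\Lambda$, the remaining values follow by enlarging $C$.
\end{proof}

\subsection{Application to inverse problems for the time-fractional equation}

The use of the Laplace transform below is standard. See \cite{KST} for logarithmic stability results for fractional diffusion with regular coefficients.

\begin{proof}[\bf Proof of Theorem \ref{thm-isp}]
Extend $R$ by zero for $t>T$, and solve \eqref{frac} on $(0,\infty)$. Put
\[
\Phi(s)=s+\sum_jq_js^{\alpha_j},\qquad F(z)=(z+\cA_V)^{-1}g.
\]
The Laplace transform of the solution is $\hat u(s)=\hat R(s)F(\Phi(s))$ in the source problem, and $\hat u(s)=s^{-1}\Phi(s)F(\Phi(s))$ in the initial value problem.

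For $\operatorname{Re}s>0$ we have $\operatorname{Re}\Phi(s)>0$ and $|\Phi(s)|\ge|s|$. So $\|\hat u(s)\|\le CM/|s|$. By the Paley--Wiener theorem, $\e^{-t}u$ has norm at most $CM$ in $L^2(\Om\times(0,\infty))$. It follows that
\[
\|\hat u(s)\|_{L^2(\omega)}\le\cD+CM\e^{-sT/2}\qquad\text{for real }s\ge2.
\]

Let $Z=\log(M/\cD)$. We may assume that $Z$ is large, and if $\cD=0$ we let $Z$ be arbitrarily large. As $s\to\infty$ we have $s\hat R(s)\to R(0)\ne0$ and $\Phi(s)/s\to1$. Hence
\[
\|F(z)\|_{L^2(\omega)}\le CM\e^{-c_1Z}\qquad\text{for }z\in[Z,2Z].
\]
The function $\zeta\mapsto ZF(Z\zeta)$ is holomorphic outside $(-\infty,0]$, with norm at most $M/\dist(\zeta,(-\infty,0])$. Let $\mathcal C=\{1+r\e^{\pm3\pi i/4}:r\ge0\}$. By the two-constants theorem,
\[
\|ZF(Z\zeta)\|_{L^2(\omega)}\le CM\e^{-c_2Z}\qquad\text{on the part $r\le2$ of }\mathcal C.
\]
On the part $r\ge2$ we have $\operatorname{Re}\zeta\le-r/5$. With $\tau=c_2/2$, the formula
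\[
\e^{-\tau\cA_V}g=\frac1{2\pi i}\int_{\mathcal C}\e^{\tau Z\zeta}\,ZF(Z\zeta)\,d\zeta
\]
therefore gives $\|\e^{-\tau\cA_V}g\|_{L^2(\omega)}\le CM\e^{-c_3Z}$.

The component of $\e^{-\tau\cA_V}g$ orthogonal to $E_Z(V)$ has norm at most $M\e^{-\tau Z}$. We apply \eqref{spec} to the other component. The factor in \eqref{spec} is $\e^{o(Z)}$, so $\|\e^{-\tau\cA_V}g\|\le CM\e^{-c_4Z}$. Finally, for every $\lambda\ge1$,
\[
\|g\|\le\e^{\tau\lambda}\|\e^{-\tau\cA_V}g\|+CM\lambda^{-1/2}.
\]
The choice $\lambda=c_4Z/(2\tau)$ gives $\|g\|\le CMZ^{-1/2}$.
\end{proof}

\section{Conclusions and remarks}\label{sec-rem}

For every bounded measurable, uniformly elliptic medium, we have shown that almost every potential gives observability, null controllability and, for $n\ge2$, uniqueness in the lateral Cauchy problem. For stationary self-adjoint media with $n\ge3$, a time-independent potential suffices for null controllability and for stability in the fractional inverse problems. The diffusion coefficient is never perturbed.

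The results are almost sure statements. They do not decide whether a particular potential is good, and they give no constants that are uniform in the realization.

Several questions are left open. The exponent $\frac n{2n-2}$ in Theorem \ref{thm-spec} comes from comparing about $k^{n-1}$ constraints with about $\Lambda^{n/2}$ parameters. We do not know whether it can be lowered to $\frac12$, and for $n=2$ this comparison does not give an exponent below one. Theorem \ref{thm-ucp} gives no rate of stability. Its proof also does not cover the fractional terms, because with memory the local estimate (H1) involves the whole past of the solution. Finally, Theorem \ref{thm-isp} requires constant $q_j$ and a factor $R$ independent of $x$.

\end{document}
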